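# The ACC for log canonical thresholds in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We deduce Shokurov's ACC conjecture for log canonical thresholds in positive characteristic from the existence of log resolutions. The result holds in every dimension and is uniform in the characteristic. In particular, the conjecture is true for all threefold pairs, and for all fourfold pairs that have a log resolution. The main step is a uniform birationality theorem for pairs of log general type. We use neither the Minimal Model Program nor any vanishing theorem besides Serre's.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Algebras stable under the Cartier operator. 4. Uniform birationality. 5. Log canonical thresholds.

## 1. Introduction

Depth and vanishing statements for the singularities of the Minimal Model Program (MMP) break down in every positive characteristic. For instance, Posva's $\alpha_p$-quotients [Pos25] include terminal singularities that are not $S_3$, and stable families with a special fiber that is not $S_2$. In characteristic $0$, the finiteness theorems behind the MMP and KSBA moduli theory are proved with such statements, so one may fear that they fail as well. This article shows that one of the central ones, the ascending chain condition (ACC) for log canonical thresholds, survives as soon as singularities can be resolved.

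We use the resolution conjecture in the following form.

> $(\mathrm R_d)$ Let $W$ be an integral projective scheme of dimension $\le d$ over an $F$-finite field, and let $S\subsetneq W$ be closed. There is a projective birational morphism $V\to W$, with $V$ regular, such that the union of the exceptional locus and the preimage of $S$ is an snc divisor.

This is a theorem for $d\le3$: see [CP19, CJS20], and [BMP+23, §2] for projectivity.

**Theorem 1** (Theorem 5.2). *Fix $n$ and two sets $I\subset[0,1]$, $I'\subset\mathbb R_{>0}$ satisfying the descending chain condition (DCC). If $n\ge5$, assume $(\mathrm R_{n-1})$. Consider the thresholds $\operatorname{lct}(X,B;D)$ where:*

- *$(X,B)$ is an lc pair of dimension $n$ over an algebraically closed field of arbitrary positive characteristic, with coefficients in $I$;*
- *$D\neq0$ is $\mathbb R$-Cartier with coefficients in $I'$;*
- *$(X,B+D)$ has a projective log resolution.*

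*The set of these thresholds satisfies the ACC.*

In characteristic $0$ this is the theorem of Hacon, McKernan and Xu [HMX14]. In positive characteristic it was known for surfaces [Ale93], and for threefolds when $p>5$ [Bir16]. An analogue for $F$-pure thresholds is due to Sato [Sat21]. The four-dimensional case is recorded as open by Waldron [Wal26], who assumes log resolutions and has to work around it.

We derive Theorem 1 from a global statement.

**Theorem 2** (Theorem 4.1). *Fix $d$ and a DCC set $I\subset[0,1]$. If $d\ge4$, assume $(\mathrm R_d)$. There are $\delta>0$ and $m_0$, independent of the characteristic, with the following property. Let $(Y,\Delta)$ be a projective snc pair of dimension $d$, with coefficients in $I$, such that $K_Y+\Delta$ is big. Then $K_Y+(1-\delta)\Delta$ is big, and $|\lfloor m(K_Y+\Delta)\rfloor|$ is birational for every $m\ge m_0$.*

Over $\mathbb C$ this is due to Hacon–McKernan, Takayama and Tsuji when $\Delta=0$ [HM06, Tak06, Tsu07], and to [HMX14] in general. For recent boundedness results on threefolds of large characteristic, see [Jia26] and the work of Liu cited there.

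Here is an outline of the proofs. The characteristic $0$ argument restricts to lc centers, applies subadjunction, and lifts sections by Kawamata–Viehweg vanishing. Two tools replace these steps.

The first tool (§3) is a valuative criterion for asymptotic membership in a graded algebra that is stable under the Cartier operator. The algebra need not be finitely generated. The only valuations that matter are discrete and have small discrepancy, and their integrality produces the coefficients of the different. The role of stability is modelled on Shokurov's saturation [Sho03] and on the use of Frobenius-stable sections in [HX15]. The valuations are built by a procedure of Berkovich [Ber90, §1.2].

The second tool (§4.3) is a fibration whose generic fiber is bounded, obtained from jets at the generic point. In characteristic $0$ such fibrations come from the differentiation method of [EKL95, HK03]; see also [AI20, FL25]. We differentiate along the variety itself, which is affordable because the canonical divisor is dominated by the polarization. The geometric generic fiber may be non-lc or non-reduced, so we keep its imperfect ground field. We conclude with a finiteness argument for toroidal valuations in the spirit of [HMX13].

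**Remark.** We have not removed the resolution hypotheses. Theorem 1 is conditional for $n\ge5$, and for $n=4$ it covers only pairs with a log resolution. Proofs of resolution in large, and even arbitrary, characteristic are announced in [JS26]. We do not use them. Note that $(\mathrm R_d)$ involves imperfect ground fields.

### 1.1. Consequences for KSBA moduli theory

The pathological stable pairs of [Pos25] have arbitrarily small boundary coefficients. Once the coefficients lie in a DCC set, the numerical picture is the one familiar from characteristic $0$.

**Corollary 3.** *Fix $n$ and a DCC set $I\subset[0,1]$. If $n\ge4$, assume $(\mathrm R_n)$. There are $m_0$ and $\delta>0$, independent of the characteristic, such that:*

1. *every normal stable pair $(X,\Delta)$ of dimension $n$ with coefficients in $I$ has volume $\ge m_0^{-n}$, and $|\lfloor m_0(K_X+\Delta)\rfloor|$ is birational;*
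2. *let $(X,\Delta)\to C$ be a family of $n$-dimensional pairs over a smooth curve, with $X$ normal, reduced fibers and coefficients in $I$. Assume that $K_X$ and $\Delta$ are $\mathbb R$-Cartier, and that each $(X,\Delta+X_c)$ has a projective log resolution. If each $(X,(1-\delta)(\Delta+X_c))$ is lc, then the family is locally stable.*

The first part is Theorem 2 applied to a log resolution, and the second is a case of Theorem 5.1.

**Question.** (1) Do the volumes in Corollary 3 satisfy the DCC? (2) Can the resolution hypotheses be avoided?

## 2. Preliminaries

### 2.1. Conventions and notations

The field $k$ is algebraically closed of characteristic $p>0$, and $q$ denotes a power of $p$. We follow [Kol13] for pairs.

1. Let $F/k$ be a function field of dimension $d$, and $\omega_F=\bigwedge^d\Omega_{F/k}$. An *$m$-form* is an element of $\omega_F^{\otimes m}$. If $k\subset K\subset F$, the canonical sheaf of a normal model of $F/K$ is viewed inside $\omega_F$. A *divisor of $F/K$* is a divisorial valuation trivial on $K$. For a divisor $E$ and an $m$-form $\eta$ we put
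$$a_E(\eta)=\operatorname{ord}_E(\eta)+m .$$

2. A *dlog form* is a nonzero form $\xi=d\log t_1\wedge\dots\wedge d\log t_d$. An $m$-form is *logarithmic* at a valuation $v$ if it lies in $\mathcal O_v\,\xi^m$ for some dlog form $\xi$.

3. Let $(V,\Sigma)$ be a regular scheme with a reduced snc divisor. Local sections of $\omega_V(\Sigma)^{\otimes m}$ are logarithmic at every valuation centered in their domain. The divisors of log discrepancy $0$ are called *toroidal*: they are the monomial valuations at the strata of $\Sigma$, with positive coprime integral weights. The other divisors centered on $V$ have log discrepancy $\ge1$.

4. On a variety that is projective over an affine one, bigness and pseudo-effectivity are relative. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. A linear system is *birational* (resp. *generically finite*) if the ratios of its sections generate the function field (resp. contain a transcendence basis).

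5. We use the decomposition $D=P_\sigma(D)+N_\sigma(D)$ of a pseudo-effective $\mathbb R$-divisor on a regular projective variety [Nak04, III.1]; the proofs there work over any field. The divisor $N_\sigma(D)$ is effective, subadditive, homogeneous and depends only on the numerical class of $D$. For big $D$ it is the limit of $\frac1m\operatorname{Fix}|\lfloor mD\rfloor|$, and $N_\sigma(P_\sigma(D))=0$. In general $N_\sigma(D)=\lim_{\varepsilon\to0}N_\sigma(D+\varepsilon A)$ with $A$ ample.

6. For sequences indexed by $i\in\mathbb N$ we fix a non-principal ultrafilter, to which *almost all $i$*, *bounded* and limits refer. *Fixed* means independent of $i$. The letter $C$ denotes fixed constants that may change from line to line.

7. Let $K_i$ be infinite fields with $p$-bases of bounded size. Their ultraproduct $K_\infty$ is $F$-finite or has characteristic $0$. Closed subsets of $\mathbb P^N_{K_i}$ of bounded degree define a closed subset of $\mathbb P^N_{K_\infty}$ with corresponding irreducible components [vdDS84]. Conversely, finitely many projective schemes, morphisms and divisors over $K_\infty$ specialize to almost all $K_i$. This preserves integrality, birationality, intersection numbers, dimensions of spaces of sections and fixed divisors. By Zariski's Jacobian criterion it also preserves regularity.

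### 2.2. The Cartier operator

Let $C_q\colon\omega_F\to\omega_F$ be the iterated Cartier operator. It is surjective, it satisfies $C_q(f^q\eta)=fC_q(\eta)$, and it fixes dlog forms. It sends sections of $K+qD$ to sections of $K+D$. The same holds with a reduced divisor added to $K$, compatibly with residues. In particular $a_E(C_q\eta)\ge a_E(\eta)/q$.

In formal coordinates, $C_q$ sends $\zeta^{q(\gamma+\mathbf 1)-\mathbf 1}d\zeta$ to $\zeta^\gamma d\zeta$ and kills the other monomials. Here $\mathbf 1=(1,\dots,1)$.

The following argument is standard, see for example [Sch14].

**Lemma 2.1.** *Let $T$ be an $F$-finite Noetherian affine scheme and $h\colon W\to\mathbb P^d_T$ a projective morphism. Let $H=h^*\mathcal O(1)$, let $\mathcal M$ be coherent on $W$, and let $l>d$. Then $h_*F^q_*(\mathcal M(qlH))$ is globally generated for $q\gg0$.*

*Proof.* This sheaf is $F^q_*(h_*\mathcal M)\otimes\mathcal O(l)$, which is $0$-regular by Serre vanishing. ∎

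**Corollary 2.2.** *Let $Y$ be a regular variety of dimension $d$ over an $F$-finite field, projective over an affine variety. Assume that $|H|$ is generically finite, and that the divisor $D$ is big or zero. Then $K_Y+(d+1)H+D$ has a nonzero section, and $|K_Y+(d+2)H+D|$ is birational.*

*Proof.* Choose ratios $z_1,\dots,z_d$ of sections of $H$, with a common denominator, that form a transcendence basis. Apply Lemma 2.1 to the canonical sheaf of the normalized graph of $z$. Push forward to $Y$, multiply by a nonzero section of $qD$, and apply $C_q$. We find that the sections of $K_Y+(d+1)H+D$ span $\omega_F$ over the field generated by the $z_j$. Both claims follow. ∎

### 2.3. Toroidal divisors

**Lemma 2.3.** *Let $g$ be a function from the toroidal divisors of $(V,\Sigma)$ to an ACC set. There is a finite set $\mathcal P$ of toroidal divisors, containing the components of $\Sigma$, with the following property. For every toroidal $E$ there is $P\in\mathcal P$ with the same center, such that $g(P)\ge g(E)$ and $a_E(\eta)\ge a_P(\eta)$ for every local section $\eta$ of $\omega_V(\Sigma)^{\otimes m}$ at that center.*

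*Proof.* Fix a stratum. Write $P\le E$ if each weight of $P$ is at most the corresponding weight of $E$, and $g(P)\ge g(E)$. By Dickson's lemma and the ACC there are finitely many minimal elements, and every element lies above one of them. The number $a_E(\eta)$ is the value at $E$ of a regular function, so it increases with the weights. ∎

The divisors in $\mathcal P$ can be extracted by a sequence of blow-ups of strata.

## 3. Algebras stable under the Cartier operator

Let $\mathbb F$ be a Laurent polynomial ring over $F$, graded by its lattice of exponents. We fix a degree $\kappa$ and an identification $\mathbb F_\kappa=\omega_F$, so that $m$-forms are the elements of degree $m\kappa$. **In this section all elements are homogeneous.** Define
$$\Phi_q(\eta h^q)=C_q(\eta)\,h\qquad(\eta\in\mathbb F_\kappa,\ h\in\mathbb F),$$
and let $\Phi_q=0$ in the degrees that are not congruent to $\kappa$ modulo $q$.

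A *valuation* of $\mathbb F$ is a homomorphism $w$ from the nonzero elements to $\mathbb R$ that satisfies the ultrametric inequality in each degree.

Let $\mathcal A\subset\mathbb F$ be a graded $k$-subalgebra such that every element of $\mathbb F$ is a quotient of two elements of $\mathcal A$.

**Definition 3.1.** Let $\delta\ge0$ and $0\ne\pi\in\mathcal A$. We say that $\mathcal A$ is *$(\delta,\pi)$-stable* if there is $0\ne\pi_0\in\mathcal A$ such that
$$\Phi_q(\pi_q\mathcal A)\subset\mathcal A\quad\text{for all }q,\qquad\text{where }\pi_q=\pi_0\,\pi^{\lceil\delta q\rceil}.$$
An element $y\in\mathbb F$ is *almost in $\mathcal A$* if there are $0\ne c\in\mathcal A$ and integers $0\le l_n=o(n)$ such that $c^{l_n}y^n\in\mathcal A$ for all $n$.

**Proposition 3.2.** *Assume that $\mathcal A$ is $(\delta,\pi)$-stable and that $y$ is not almost in $\mathcal A$. Then there is a valuation $w$ of $\mathbb F$, non-negative on $\mathcal A$, such that $w(y)<0$ and*
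$$w(\xi h)\ge0\quad\text{for every dlog form }\xi\text{ and every }h\text{ with }w(h)>\delta w(\pi).\tag{3.1}$$

*Proof.* Choose a smooth affine model of $F$ with trivial canonical bundle. Choose $0\neq c\in\mathcal A$ such that $\mathcal B=\mathcal A[1/c]$ contains:

- the coordinate ring of this model, a generator of its canonical bundle and the inverse of that generator;
- a unit in each degree;
- the elements $y$, $\pi^{-1}$ and $\pi_0^{-1}$.

Regular rings are strongly $F$-regular. So for each $0\ne f\in\mathcal B$ there are $q$ and $f'\in\mathcal B$ with
$$\Phi_q(\pi_qff')=1.\tag{3.2}$$

**Step 1: A seminorm.** For $f\in\mathcal B$ put
$$\nu(f)=\sup\{l/n\mid f^n\in c^l\mathcal A,\ n\ge1,\ l\in\mathbb Z\}\in\mathbb R\cup\{\infty\}.$$
If $\nu(f)>t$ then $f^n\in c^{\lfloor tn\rfloor}\mathcal A$ for all $n\gg0$. Hence $\nu(y)<0$, and $\mu=\nu$ satisfies
$$\mu(ff')\ge\mu(f)+\mu(f'),\quad \mu(f^n)=n\mu(f),\quad \mu(cf)=\mu(f)+1,\quad \mu(f+f')\ge\min\{\mu(f),\mu(f')\}.\tag{3.3}$$
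For the last inequality, take $q$-th powers. We claim that $\mu=\nu$ also satisfies
$$\mu(f)>0\ \Longrightarrow\ \mu(\Phi_q(\pi_qf))\ge0 .\tag{3.4}$$

Indeed, suppose $\nu(f)>0$. Then the ideal $\mathfrak c=\{a\in\mathcal A\mid af^n\in\mathcal A\ \forall n\}$ contains a power $c^N$. Put $z=\Phi_q(\pi_qf)$. For $a\in\mathfrak c$ we have
$$zaf^n=\Phi_q(\pi_qa^qf^{1+qn})\in\mathcal A.$$
Thus $z\mathfrak c\subset\mathfrak c$. So $c^Nz^n\in\mathcal A$ for all $n$, and $\nu(z)\ge0$.

**Step 2: A valuation.** Consider the functions $\mu\ge\nu$ that satisfy (3.3), (3.4) and $\mu(y)=\nu(y)$. These conditions pass to suprema of chains, so there is a maximal such $\mu$.

We have $\mu(1)=0$ because $\mu(y)$ is finite. Moreover $\mu(f)$ is finite for every $f\neq0$. Otherwise (3.2), and (3.4) applied to $ff'c^{-q}$, would give $\mu(c^{-1})\ge0$.

For $0\ne u\in\mathcal B$ define the increasing limit
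$$\mu_u(f)=\lim_{n\to\infty}\big(\mu(fu^n)-n\mu(u)\big).$$
Then $\mu_u\ge\mu$, and $\mu_u$ satisfies (3.3). Let us check (3.4). Suppose $\mu_u(f)>q\varepsilon>0$, and put $z=\Phi_q(\pi_qf)$. By Dirichlet's theorem there are arbitrarily large $n$, and integers $l$, with $|n\mu(u)-l|<\varepsilon$. For $h=u^nc^{-l}$ with $n$ large we get $\mu(fh^q)>0$. Hence $\mu(zh)\ge0$, and so $\mu_u(z)>-\varepsilon$. Now let $\varepsilon\to0$.

Since $\mu_y(y)=\mu(y)$, maximality gives $\mu_y=\mu$. This means that $\mu(yf)=\mu(y)+\mu(f)$ for all $f$. Therefore $\mu_u(y)=\mu(y)$ for every $u$, and maximality gives $\mu_u=\mu$. So $\mu$ is multiplicative, and it extends to a valuation $w$ of $\mathbb F$.

**Step 3: Proof of (3.1).** Choose $0\neq u\in\mathcal B$ with $u\xi,uh\in\mathcal B$. As above, choose $h'=u^nc^{-l}$ with $n\ge2$ and $|w(h')|<\varepsilon$. The element $f=\xi(hh')^q/\pi_q$ lies in $\mathcal B$. It has positive value if $\varepsilon$ is small and $q\gg0$. Since $\Phi_q(\pi_qf)=\xi hh'$, property (3.4) gives $w(\xi h)\ge-\varepsilon$. Let $\varepsilon\to0$. ∎

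Suppose that a valuation $w$ restricts to $\rho\cdot\operatorname{ord}_E$ on $F$, where $\rho\ge0$. There is a unique number $A(w)$ such that
$$w(\eta)=\rho\,a_E(\eta)-mA(w)\qquad\text{for all }m\text{-forms }\eta .\tag{3.5}$$
If $w$ is trivial on $F$, we omit the first term. If $w$ is $\mathbb Z$-valued, then $\rho$ and $A(w)$ are integers.

**Lemma 3.3.** *Let $w$ be a non-trivial valuation satisfying (3.1), such that $v=w|_F$ has a center on a smooth model of $F$. After rescaling $w$, one of the following holds:*

1. *the value group of $w$ is dense, and $w(\xi)\ge-\delta w(\pi)$ for all dlog forms $\xi$;*
2. *the value group of $w$ is $\mathbb Z$, the valuation $v$ is trivial or divisorial, and $A(w)\le1+\delta w(\pi)$.*

*Proof.* The dense case follows at once from (3.1). If the value group is $\mathbb Z$, then (3.1) gives $w(\xi)\ge-1-\delta w(\pi)$ for all dlog forms. Assume that $v$ is non-trivial. Blow up its center repeatedly, localizing each time at the generic point of the center.

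On each of these regular models, the canonical sheaf is generated at the center by a form $dt_1\wedge\dots\wedge dt_d$ with $t_j\in\mathcal O_v$. Such a form has value $\ge-1-\delta w(\pi)$. On the other hand, blowing up a center of codimension $\ge2$ lowers the value of the generator by at least $1$. So some center has codimension one, and $v=\rho\operatorname{ord}_E$.

The bound on $A(w)$ follows from (3.5), applied to a dlog form with $a_E=0$, or to any dlog form if $v$ is trivial. ∎

Now fix nonzero elements $x_1,\dots,x_s\in\mathcal A$ and weights $b_1,\dots,b_s\in(0,1]$. Put $\beta(w)=\sum_jb_jw(x_j)$. The next function plays the role of one minus the coefficient of the different.

**Definition 3.4.** For a divisor $E$ of $F$, let $g(E)\in[0,1]$ be the supremum of $0$ and of the numbers
$$\frac{1-\beta(w)}{\rho}.$$
Here $w$ runs through the $\mathbb Z$-valued valuations that are non-negative on $\mathcal A$, restrict to $\rho\operatorname{ord}_E$ with $\rho\ge1$, and satisfy $A(w)\ge1$.

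If the $b_j$ lie in a DCC set $I$, then $g$ takes its values in the ACC set
$$J(I)=\{0\}\cup\Big\{\frac{1-\sum_j n_jb_j}{\rho}\ge0\ \Big|\ b_j\in I,\ n_j\in\mathbb N,\ \rho\in\mathbb N_{>0}\Big\}.$$

**Proposition 3.5.** *Let $\eta$ be an $m$-form.*

1. *Suppose that $\eta\prod x_j^{n_j}\in\mathcal A$ with $n_j\le mb_j$, and that $a_E(\eta)\ge0$. Then $a_E(\eta)\ge m\,g(E)$.*
2. *Let $w$ be as in Lemma 3.3 and non-negative on $\mathcal A$, with $v$ non-trivial. Suppose that $\eta$ is logarithmic at $v$. If $v$ is proportional to some $\operatorname{ord}_E$, suppose also that $a_E(\eta)\ge m\,g(E)$. Then*
$$w(\eta)+m\beta(w)+m\delta w(\pi)\ge0 .$$

*Proof.* For $w$ as in Definition 3.4, the hypothesis of (1) and (3.5) give
$$\rho\,a_E(\eta)\ge m(A(w)-\beta(w))\ge m(1-\beta(w)).$$
This proves (1).

Statement (2) is clear in case (1) of Lemma 3.3. In case (2) it is clear from (3.5) if $A(w)\le0$. If $A(w)\ge1$, then $w$ appears in Definition 3.4, so $\rho\,a_E(\eta)\ge m(1-\beta(w))$. We conclude by (3.5) and the bound $A(w)\le1+\delta w(\pi)$. ∎

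## 4. Uniform birationality

**Theorem 4.1.** *Assume $(\mathrm R_d)$, and let $I\subset[0,1]$ be a DCC set. There are $\delta>0$ and $m_0$, depending only on $d$ and $I$, with the following property. Let $(Y,\Delta)$ be an snc pair of dimension $d$ with coefficients in $I$, projective over an affine variety. If $L=K_Y+\Delta$ is big, then $K_Y+(1-\delta)\Delta$ is big and $|\lfloor mL\rfloor|$ is birational for $m\ge m_0$.*

The proof occupies this section. Let $b$ be the minimum of $\frac12$ and the positive elements of $I$. Put
$$\lambda=\inf\{t>0\mid tL-H\text{ is big for some divisor }H\text{ with }|H|\text{ birational}\}.$$
If $tL-H$ is big and $|H|$ is birational, Corollary 2.2 shows that $K_Y+(d+1)tL$ is big. Moreover
$$\lceil\Delta\rceil\preceq\tfrac1b(L-K_Y)\preceq\tfrac1b\big(1+(d+1)t\big)L.\tag{4.1}$$
If $t$ is bounded, the first fact provides $\delta$. By (4.1) the divisor $\lfloor mL\rfloor-K_Y-(d+2)H$ is then big for all $m$ beyond a uniform bound, and Corollary 2.2 provides $m_0$.

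So it suffices to bound $\lambda$. **Suppose that $\lambda_i\to\infty$ for a sequence of pairs $(Y_i,\Delta_i)$.** The ground fields and their characteristics may vary. We omit the index $i$, and write $F=k(Y)$.

### 4.1. A polarization and its jets

Choose $H$ with $|H|$ birational and $2\lambda L-H$ big. Choose an effective divisor
$$M\sim\big(K_Y+(d+2)H\big)+\big(K_Y+(d+1)H+\big\lceil\lceil\lambda\rceil L\big\rceil\big).$$
By Corollary 2.2 and (4.1), the system $|M|$ is birational, we may choose the divisor $K_Y\le M$, and
$$\lambda L\preceq M\preceq C\lambda L,\qquad\lceil\Delta\rceil\preceq CM.\tag{4.2}$$

Put $V_m=H^0(Y,mM)\subset F$. Choose a separating transcendence basis $z_1,\dots,z_d\in V_1$, and $z_{d+1}\in V_1$ with $F=k(z_1,\dots,z_{d+1})$. The form $dz=dz_1\wedge\dots\wedge dz_d$ is a section of $K_Y+(d+1)M$. Let $\theta\in V_{d+2}$ be its ratio with the form that defines $K_Y$.

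Let $\partial^\alpha$ be the Hasse derivatives with respect to $z_1,\dots,z_d$, and put $c_0=2d+3$.

**Lemma 4.2.** $\theta^{2|\alpha|}\partial^\alpha V_m\subset V_{m+c_0|\alpha|}$.

*Proof.* View sections of $mM$ as homogeneous functions on the $\mathbb G_m$-bundle of $M$. Then $1,z_1,\dots,z_d$ become functions $S_0,\dots,S_d$ of degree one. In local étale coordinates $t$, let $N$ be their Jacobian matrix and $j=\det N$. The function $j$ divides the function of degree $d+2$ that corresponds to $\theta$.

The equation $S(t+j\varepsilon)=S(t)+j^2\sigma$ can be rewritten as
$$\varepsilon+N^{\rm adj}Q(\varepsilon)=N^{\rm adj}\sigma,$$
where $Q$ has order $\ge2$ and regular coefficients. Its formal solution $\varepsilon(\sigma)$ has regular coefficients. Hence $j^{2|\alpha|}\partial_S^\alpha$ preserves regular functions. The operator $\partial_S^\alpha$ lowers degrees by $|\alpha|$, and the lemma follows. ∎

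Let $\Omega\supset F$ be algebraically closed of infinite transcendence degree over $k$. Let $x\in Y(\Omega)$ be the tautological point. The functions $\zeta_j=z_j-z_j(x)\in V_1\otimes\Omega$ are local coordinates of $Y_\Omega$ at $x$. An element $f\in F$ has expansion $\sum_\alpha(\partial^\alpha f)\zeta^\alpha$, which is a unit if $f\ne0$.

The *leading exponent* of a power series is its smallest exponent for the degree-lexicographic order. Let $\Gamma_m\subset\mathbb N^d$ be the set of leading exponents of $V_m\otimes\Omega$. With $\mathbf e_j$ the standard basis vectors, put
$$\ell_j=\sup\{a/m\mid a\mathbf e_j\in\Gamma_m,\ m\ge1\}\in[1,\infty].$$

**Lemma 4.3.**

1. *We have $\Gamma_m\subset\prod_j[0,m\ell_j]$.*
2. *Let $\gamma\in\mathbb N^d$ and $\tau>\sum_j(\gamma_j+1)/\ell_j$. If $D$ is a divisor such that $D-\tau M$ is big, then $K_Y+D$ has a section $f\,dz$ over $\Omega$ where $f$ has leading exponent $\gamma$.*

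Part (1) is a form of the $p$-adic criterion for order sequences [SV86]. Part (2) is close to the use of Frobenius–Seshadri constants in [MS14].

*Proof.* (1) We have $\alpha\notin\Gamma_m$ exactly when $\partial^\alpha|_{V_m}$ is an $F$-linear combination of the earlier derivatives. Suppose that $\gamma$ and $\alpha$ have disjoint supports, so that $\partial^\gamma\partial^\alpha=\partial^{\alpha+\gamma}$. Applying $\partial^\gamma$ to such a relation shows that $\alpha+\gamma\notin\Gamma_m$. Hence $(a_1,\dots,a_d)\in\Gamma_m$ implies $a_j\mathbf e_j\in\Gamma_m$ for each $j$.

(2) For each $j$ take a section that nearly computes $\ell_j$. Multiply suitable powers of these sections by bounded powers of the $\zeta_j$. For $q\gg0$ this gives a section $s\,dz$ of $K_Y+\lfloor\tau q\rfloor M$, where $s$ has leading exponent $q(\gamma+\mathbf 1)-\mathbf 1$. Multiply by a nonzero section of $qD-\lfloor\tau q\rfloor M$ defined over $k$, and apply $C_q$. ∎

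Call an index $j$ *long* if $\ell_j\to\infty$, and *short* otherwise. Let $r$ be the number of long indices, and put $e=d-r$ and $m_*=d+2$. Apply Lemma 4.3(2) with $D=(d+1)M$. We obtain, for almost all $i$,
$$\gamma\in\Gamma_{m_*}\quad\text{whenever }\gamma\text{ is fixed and supported on the long indices.}\tag{4.3}$$

### 4.2. There is a short index

**Lemma 4.4.** *We have $e\ge1$.*

*Proof.* Suppose that all indices are long. By (4.3), the divisor $m_*M$ separates $a$-jets at $x$ for each fixed $a$. So the determinant of its bundle of $a$-jets has a nonzero section. This determinant is a positive multiple of $m_*M+\frac a{d+1}K_Y$.

Fix $\varepsilon>0$. For almost all $i$ we get $-K_Y\preceq\varepsilon M$, and also $L\preceq\varepsilon M$. Therefore $\lceil\Delta\rceil\preceq C\varepsilon\lambda L$, with $C$ independent of $\varepsilon$.

Let $D=\big\lceil\lceil\varepsilon\lambda\rceil L\big\rceil$. By (4.2), the divisor $D-\tau M$ is big for some fixed $\tau>0$. Lemma 4.3(2), applied to $\gamma=0,\mathbf e_1,\dots,\mathbf e_d$, shows that $|K_Y+D|$ is generically finite. By Corollary 2.2, the divisor $H'=K_Y+(d+2)(K_Y+D)$ has a birational linear system. But $H'\preceq C\varepsilon\lambda L$. For small $\varepsilon$ this contradicts the definition of $\lambda$. ∎

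### 4.3. A fibration with bounded generic fiber

Let $R=\bigoplus_{m\ge0}V_m$ be the section ring of $M$.

**Proposition 4.5.** *For almost all $i$ there are a subfield $k\subset K\subset F$ of transcendence degree $r$, algebraically closed in $F$, and a nonzero homogeneous $\pi\in R$ of bounded degree, such that:*

1. *$\dim_K(K\cdot V_m)\le Cm^e$ for all $m\ge1$;*
2. *for each fixed $\delta>0$ and almost all $i$, there is a nonzero homogeneous $\pi_0\in R$ with the following property. For every $q$, the field $K$ is spanned over $K^q$ by the elements $y\in K$ such that $\pi_0\pi^{\lceil\delta q\rceil}y\in R$.*

*Proof.* If $r=0$, take $K=k$ and $\pi=\pi_0=1$, and use Lemma 4.3(1). Assume from now on that $r\ge1$.

**Step 1: Base loci.** Let $Y^\circ\subset Y_\Omega$ be the complement of $M$ and of the zeros of $\theta$. For $y\in Y^\circ$ and an integer $t\geq1$, let $Z_y(t)\subset Y^\circ$ be the common zero locus of all $s\in V_m\otimes\Omega$, $m\ge1$, with $\operatorname{ord}_ys>tm$.

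By Lemma 4.2, for $s\in V_m\otimes\Omega$ we have
$$\operatorname{ord}_xs>t(m+c_0j)+j\ \Longrightarrow\ s\text{ has order}>j\text{ at every point of }Z_x(t).\tag{4.4}$$
Take $j=tm$ and put $t'=2t+c_0t^2$. We obtain
$$y\in Z_x(t)\ \Longrightarrow\ Z_y(t)\subset Z_x(t').\tag{4.5}$$

**Step 2: For every large fixed $t$ we have $\dim_xZ_x(t)=e$.** Fix $a>tm_*$. By (4.3), for each long $j$ there is $u_{j,a}\in V_{m_*}\otimes\Omega$ with leading exponent $a\mathbf e_j$. These elements vanish on $Z_x(t)$. Together with the short $\zeta_j$ they generate an ideal of colength $\le a^r$ at $x$. So $\dim_xZ_x(t)\le e$.

Suppose that the dimension is smaller. Then there are $u_1,\dots,u_{r+1}$ in some $V_{m'}\otimes\Omega$, of order $>tm'$, which form a system of parameters together with linear forms $\zeta'_1,\dots,\zeta'_{e-1}$ in $\zeta$. The ring $\Omega[[\zeta]]$ is generated over $\Omega[[u,\zeta']]$ by finitely many monomials. So for $m\gg0$ the space $V_{(d+1)m}\otimes\Omega$ surjects onto
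$$\Omega[[\zeta]]\big/\big((\zeta)^{tm},\ \zeta_1'^{\,m},\dots,\zeta_{e-1}'^{\,m}\big).$$

For $t>d$ this quotient has dimension at least $m^{e-1}\big((t-d)m/d\big)^{r+1}$. By Lemma 4.3(1), the image of $V_{(d+1)m}\otimes\Omega$ modulo $(\zeta)^{tm}$ has dimension at most $Ct^rm^d$. This is a contradiction when $t$ is large. We fix such a $t$.

**Step 3: The field $K$.** Let $Z$ be an $e$-dimensional component of $Z_x(t)$ through $x$. By Step 2 it is also a component of $Z_x(t')$. Let $y$ be a generic point of $Z$ over $\overline{k(x)}$. Then $y$ lies on no other component of $Z_x(t')$.

The point $y$ is generic in $Y$ over $k$, so it is conjugate to $x$ under $\operatorname{Aut}(\Omega/k)$. In particular $\dim_yZ_y(t)=e$. By (4.5), $Z$ is the only component of $Z_y(t)$ through $y$. Hence $Z$ is stable under $\operatorname{Aut}(\Omega/k(y))$, and its field of definition $K_1$ lies in the perfect closure of $k(y)$. Since $y$ is generic in $Z$ over $K_1$, the field $K_1$ has transcendence degree $d-e=r$.

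After conjugating we may assume that $y=x$. Put $K=F\cap\overline{K_1}$. Then $Z\subset Z_x(t)$ is smooth at $x$, and it is the reduced geometric generic fiber of $F/K$. Let $(\mathcal O_Z,\mathfrak p)$ denote the local ring of $Y_\Omega$ at the generic point of $Z$.

**Step 4: Bounds on $Z$.** Put $a_0=tm_*+1$ and $u_j=u_{j,a_0}$. The $u_j$ form a regular sequence in $\mathcal O_Z$. They generate an ideal $\mathfrak q$ of colength $\le a_0^r$.

Let $h(m)$ be the dimension of the restriction of $V_m\otimes\Omega$ to $Z$. Consider the products $f\,u^\alpha$, where $f$ runs through lifts of a basis of this restriction and $\alpha\in\{0,\dots,m-1\}^r$. A non-trivial linear combination of them does not lie in $\mathfrak q^{rm}$. So it has order $\le Cm$ along $Z$, and by (4.4) it has order $\le Cm$ at $x$. Thus $m^rh(m)\le Cm^d$, that is, $h(m)\le Cm^e$.

Membership in $\mathfrak p^\mu$ is tested by the derivatives of order $<\mu$. So Lemma 4.2 gives, for each fixed $\mu$,
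$$\dim\operatorname{im}\big(V_m\otimes\Omega\to\mathcal O_Z/\mathfrak p^\mu\big)\le Cm^e.\tag{4.6}$$

We also have
$$\operatorname{ord}_x(s|_Z)\le C\quad\text{if }s\in V_{m_*}\otimes\Omega\text{ and }s|_Z\ne0.\tag{4.7}$$
To see this, use $e$ of the $\zeta_j$ as coordinates on $Z$. Let $\gamma_1$ be a largest entry of the leading exponent of $s|_Z$. Consider the products $s^n\zeta^\beta$ with $n\le m$, $\beta_1<\gamma_1$, and $\beta_j\le m$ for $j>1$. They have distinct leading exponents on $Z$. So $\gamma_1m^e\le h(Cm)$ for $m\gg0$, and $\gamma_1$ is bounded.

**Step 5: Functions on the base.** Choose elements $s_l\in V_{m_*}$ whose restrictions to $Z$ form a basis of the restriction of $V_{m_*}\otimes\Omega$. There are boundedly many of them. For $s\in V_{m_*}$ write
$$s|_Z=\sum_lc_l(s)\,s_l|_Z.$$
The coefficients $c_l(s)$ lie in the perfect closure of $K$, because $Z$ is defined over it. Evaluating at $x$ gives $s=\sum_lc_l(s)s_l$ in $\Omega$.

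**Claim.** *There are a bounded power $q_0$ of $p$, a bounded $m_1$ and $0\ne\pi\in V_{m_1}$, such that every $c_l(s)^{q_0}$ lies in*
$$\Lambda=\{y\in K\mid\pi y\in V_{m_1}\}.$$

*Proof of the claim.* We work in the ultraproducts $F_\infty\subset\Omega_\infty$. Let $F_b\subset F_\infty$ be the field of ratios of elements of $V_m$, with $m$ bounded. It is algebraically closed in $F_\infty$, because $R$ is integrally closed. By Lemma 4.2, the Taylor coefficients of fixed order of an element of $V_{m_*}$ lie in $F_b$.

The conditions that define $u_j$ are linear equations on jets of bounded order. So we may choose $u_j$ as an $F_b$-linear combination of boundedly many elements of $V_{m_*}$.

The formal germ of $Z$ at $x$ is the graph of $r$ power series in $e$ of the $\zeta_j$. Taking the ultraproduct of each coefficient, we get a prime ideal $\hat{\mathfrak p}\subset\Omega_\infty[[\zeta]]$ of height $r$. It contains the expansions of the $u_j$. These have coefficients in $F_b$, and their leading exponents show that they generate an ideal of height $r$. So $\hat{\mathfrak p}$ is one of the finitely many minimal primes of that ideal. Hence it has a finite orbit under $\operatorname{Aut}(\Omega_\infty/F_b)$.

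By (4.7), the expansions of the $s_l$ are linearly independent modulo $\hat{\mathfrak p}$. So each $c_l(s)$ also has a finite orbit, and is algebraic over $F_b$. Since it is purely inseparable over $F$, some bounded $p$-power of it lies in $K$, and therefore in $F_b$.

Finally, choose boundedly many $s'_n\in V_{m_*}$ whose jets of order $\le tm_*$ form an $F$-basis of the span of all such jets. For any $s\in V_{m_*}$ there are $f_n(s)\in F$ such that $s-\sum_nf_n(s)s'_n\in V_{m_*}\otimes\Omega$ has order $>tm_*$. This difference vanishes on $Z$, so
$$c_l(s)=\sum_nf_n(s)\,c_l(s'_n).$$
By Cramer's rule, $f_n(s)$ is a combination of the $\partial^\alpha s$ with $|\alpha|\le tm_*$, whose coefficients lie in $F_b$ and do not depend on $s$. Take $q_0$ that works for all the $c_l(s'_n)$. Lemma 4.2 then provides a common denominator $\pi$. ◊

**Step 6: Conclusion.** Let $B$ be a smooth affine model of $K$. Let $\mathfrak n$ be the maximal ideal of the local ring of $B_\Omega$ at the image of $x$. For each fixed $a\ge a_0$, the claim allows us to write
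$$u_{j,a}^{q_0}=\sum_ly_{jl}\,s_l^{q_0},\qquad y_{jl}\in\Lambda\otimes\Omega .$$
The $s_l^{q_0}$ are linearly independent on $Z$, so $y_{jl}\in\mathfrak n$.

Taking $a=a_0$, we see that $\mathfrak n\mathcal O_Z\supset\mathfrak p^\mu$ with $\mu=(q_0a_0)^r$. The space $(K\cdot V_m)\otimes_K\Omega$ is the image of $V_m\otimes\Omega$ in $\mathcal O_Z/\mathfrak n\mathcal O_Z$. So (1) follows from (4.6).

Now let $a$ be large. By (4.4) we have $u_{j,a}\in\mathfrak n^{\lfloor a/C\rfloor}\mathcal O_Z$, with $C$ independent of $a$. The ring $\mathcal O_Z$ is flat over $B_\Omega$, and the $s_l^{q_0}$ are linearly independent modulo $\mathfrak n$. Hence $y_{jl}\in\mathfrak n^{\lfloor a/C\rfloor}$.

The $y_{jl}$ generate an $\mathfrak n$-primary ideal, because its extension to $\mathcal O_Z$ contains the $u_{j,a}^{q_0}$. So $\Lambda\otimes\Omega$ contains a system of parameters $y_1,\dots,y_r$ of order $\ge\lfloor a/C\rfloor$. The completed local ring of $B_\Omega$ is generated over $\Omega[[y]]$ by a finite set $S\subset\mathcal O(B)$.

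We have $\mathfrak n^{rq}\subset\mathfrak n^{[q]}$. Choose $a$ such that $r/\lfloor a/C\rfloor\le\delta$. Then $S\cdot\Lambda^{\lceil\delta q\rceil}$ spans
$$\mathcal O_{B_\Omega}/\mathfrak n^{[q]}=K\otimes_{K^q}\Omega.$$
So it spans $K$ over $K^q$. Statement (2) follows, with $\pi_0$ a common denominator of $S$. ∎

### 4.4. Forms on the generic fiber

Write $\Delta=\sum b_jD_j$, and put
$$\mathcal C=\bigoplus_{n,\,n_j,\,m\,\in\,\mathbb Z}H^0\Big(Y,\ nK_Y+\sum_jn_jD_j+mM\Big),\qquad\mathcal A=K\cdot\mathcal C .$$
Let $\kappa$ be the degree of $K_Y$. Let $x_j$ and $s_0$ be the canonical sections of $D_j$ and $M$. The algebra $\mathcal C$ is preserved by every $\Phi_q$. By Proposition 4.5(2), for each fixed $\delta>0$ the algebra $\mathcal A$ is therefore $(\delta,\pi)$-stable for almost all $i$.

By Proposition 4.5(1), the ring $V_0=\mathcal O(Y)$ is algebraic over $K$, hence contained in $K$. So every valuation of $F/K$ has a center on $Y$.

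Let $g$ be the function of Definition 3.4, restricted to the divisors of $F/K$. It has the following properties.

- Its values lie in $J(I)$. In particular, $g(E)<1$ implies $g(E)\le1-b$.
- We have $g(E)=1$ if $E$ is a prime divisor on $Y$ that is not a component of $\Delta$. Indeed, the order of vanishing of sections along $E$ is a valuation $w$ with $\rho=A(w)=1$ and $\beta(w)=0$.
- Sections $\eta$ of $\lfloor mL\rfloor$ satisfy $a_E(\eta)\ge m\,g(E)$ for all $E$, by Proposition 3.5(1).

Let $U$ be the $K$-span of $1,z_1,\dots,z_{d+1}$. Let $\operatorname{ord}_EU$ be the minimal order of its elements along $E$. We say that an $m$-form $\eta$ is *$l$-admissible* if
$$a_E(\eta)\ge m\,g(E)+l\operatorname{ord}_EU\quad\text{for all divisors }E\text{ of }F/K .$$
For a finite-dimensional $K$-space $N$ of forms, let $N^n$ be the span of its $n$-fold products. Put $\deg N=\lim e!\dim_K(N^n)/n^e$.

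**Proposition 4.6.** *There is a constant $C$ with the following property. For each fixed $\delta>0$ and almost all $i$, for all $m,l\ge0$, every finite-dimensional space $N$ of $l$-admissible $m$-forms satisfies*
$$\deg N\le C(l+\delta m+1)^e.$$

*Proof.* Let $\eta\in N$. We claim that
$$y=\eta\cdot\prod_jx_j^{\lceil mb_j\rceil}\cdot\pi^{\lceil\delta m\rceil}s_0^l$$
is almost in $\mathcal A$. If not, let $w$ be given by Proposition 3.2, and let $v=w|_F$. The valuation $v$ is trivial on $K$.

Choose $u\in U$ of minimal value. By $(\mathrm R_d)$ there is a regular projective model of $F/K$ on which $U$ is free and the divisors of $\eta$ and $u$ have snc support. Admissibility then shows that $\eta/u^l$ is logarithmic at $v$. If $v$ is non-trivial, Proposition 3.5(2) applies to $\eta/u^l$. Since $us_0\in\mathcal A$, it gives $w(y)\ge0$.

If $v$ is trivial, then $w(\eta)=-mA(w)$. A nonzero section of some $\lfloor m'L\rfloor$ shows that $A(w)\le\beta(w)$. So again $w(y)\ge0$. Both cases contradict the choice of $w$, which proves the claim.

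The degree of $y$ is the divisor $D=\lceil mL\rceil+(\lceil\delta m\rceil\deg\pi+l)M$. By (4.2) we have $L\preceq\delta M$ for almost all $i$. So $m'M-D$ is big for some integer $m'\le C(l+\delta m+1)$.

Apply the claim to a basis of $N$. For $n\gg0$, multiplication by a single nonzero element then embeds $N^n$ into $K\cdot V_{m'n}$. We conclude by Proposition 4.5(1). ∎

### 4.5. End of the proof of Theorem 4.1

**Step 1: A bounded model.** Let $W\subset\mathbb P^{d+1}_K$ be the model of $F/K$ defined by $U$. From now on $H$ denotes the hyperplane at infinity, and its pullbacks. Proposition 4.6, applied to $N=U$, shows that $W$ has bounded degree.

Let $\Sigma_0$ be the sum of the finitely many prime divisors on the normalization $W^\nu$ that have $g<1$. We show that $\Sigma_0$ has bounded degree as well.

Choose a dlog form $\xi_*$ that generates $\omega_{W^\nu}(\Sigma_0)$ at the generic points of $\Sigma_0$. Choose a dense open set containing these points on which $W^\nu$ and $\Sigma_0$ are regular and $\xi_*$ is a generator. Let $\mathfrak c$ be the ideal of its complement, and put $\mathcal M=\mathfrak c\,\xi_*$. Local sections of $\mathcal M$ have $a_E\ge0$ for the components of $\Sigma_0$, and $a_E\ge1$ for all other divisors.

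Apply Lemma 2.1 to $\mathcal M$ and a finite linear projection $W^\nu\to\mathbb P^e_K$, and then apply $C_q$. We obtain a section $\xi$ of $\omega_{W^\nu}(\Sigma_0+(d+1)H)$ that vanishes on no component of $\Sigma_0$, and satisfies
$$a_E(\xi)\ge1+(d+1)\operatorname{ord}_EU$$
for every $E$ other than these components. The form $dz$ satisfies this inequality for all $E$. So, as a section of the same sheaf, it vanishes on $\Sigma_0$.

Put $m=\lceil1/b\rceil$. The space $N=U\cdot\langle\xi,dz\rangle\cdot(dz)^{m-1}$ consists of $(m(d+1)+1)$-admissible $m$-forms. Moreover $\deg N\ge\Sigma_0\cdot H^{e-1}$. So Proposition 4.6 bounds the degree of $\Sigma_0$.

Now resolve the ultraproduct of $W$ together with the image of $\Sigma_0$. For this we use $(\mathrm R_d)$, or Hironaka's theorem if $K_\infty$ has characteristic $0$. Specializing, we get snc pairs $(V,\Sigma)\to W$ such that $g=1$ on every prime divisor of $V$ outside $\Sigma$.

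**Step 2: A limit boundary.** The toroidal divisors of $(V,\Sigma)$ are indexed by a fixed set. For each of them let $g_\infty(E)=\lim_ig(E)$. These limits lie in the closure of $J(I)$, which is an ACC set. For each $E$, the ACC gives $g(E)\ge g_\infty(E)$ for almost all $i$.

Apply Lemma 2.3 to $g_\infty$. Let $(V',\Sigma')\to(V,\Sigma)$ be a fixed sequence of blow-ups of strata that extracts $\mathcal P$. Put
$$L'=K_{V'}+\sum_{E\subset\Sigma'}(1-g_\infty(E))\,E .$$
Sections of $\lfloor mL\rfloor$ are sections of $\lfloor mL'\rfloor$. So $L'$ is big for almost all $i$.

Over $K_\infty$, choose a very ample divisor $A$ on $V'$ and an integer $a$ with $A\le aH$. Enlarging $a$, choose also $0\ne u\in U^a$ that vanishes on $\Sigma$ as a section of $aH$. Specialize these data.

Fix an integer $t\ge1$, and let $\eta$ be a section of $\lfloor m(A+tL')\rfloor$. By Lemma 2.3, every toroidal $E$ satisfies
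$$a_E(\eta u^m)\ge mt\,g_\infty(E)+m|E|+2ma\operatorname{ord}_EU,$$
where $|E|\ge1$ is the sum of its weights.

Only finitely many $E$ have $|E|<t$, and they satisfy $g(E)\le g_\infty(E)+1/t$ for almost all $i$. For the others, $m|E|\ge mt\,g(E)$. Non-toroidal divisors have log discrepancy $\ge1\ge g$. Hence $\eta u^m$ is a $2ma$-admissible $mt$-form.

Apply Proposition 4.6 with $\delta=1/t$ to
$$N=u^m\cdot H^0(\lfloor m(A+tL')\rfloor)\cdot H^0(mA).$$
If $P$ is the mobile part of $|\lfloor m(A+tL')\rfloor|$, then $\deg N\ge P\cdot(mA)^{e-1}$. So for each fixed $t$, almost all $i$ and all $m\geq1$ we have
$$\operatorname{Mob}|\lfloor m(A+tL')\rfloor|\cdot A^{e-1}\le Cm,\qquad C\text{ independent of }t.\tag{4.8}$$

**Step 3: The contradiction.** By Corollary 2.2, the divisor $K_{V'}+(e+1)A+\lceil tL'\rceil$ has a nonzero section for each fixed $t$. This passes to $K_\infty$, so $L'$ is pseudo-effective over $K_\infty$.

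The bound (4.8) also passes to $K_\infty$, for each $t$ and $m$. It gives $P_\sigma(L')\cdot A^{e-1}=0$ there. A pseudo-effective class of degree zero is numerically trivial. So over $K_\infty$ we have
$$L'\equiv N'=N_\sigma(L')\ge0 .$$

A numerically trivial $\mathbb R$-divisor is a combination of numerically trivial integral divisors. These are characterized by the equation $D\cdot A^{e-1}=0$, together with $D^2\cdot A^{e-2}=0$ if $e\ge2$. Hence the relation $L'\equiv N'$ specializes to almost all $i$.

For such $i$ the divisor $N'$ is big. In particular it is nonzero; let $\varepsilon>0$ be its smallest coefficient, which is fixed. Put $P=P_\sigma(N')$, computed over $K_i$. Then $P$ is effective, nonzero, and $P\le N'$. Let $\tau$ be maximal with $\tau P\le N'$. Some coefficient of $\tau P$ is at least $\varepsilon$. Since $N_\sigma(A+t\tau P)=0$, we obtain
$$P_\sigma(A+tL')\cdot A^{e-1}\ge t\tau\,P\cdot A^{e-1}\ge t\varepsilon .$$
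For large fixed $t$ this contradicts (4.8). Theorem 4.1 is proved. ∎

## 5. Log canonical thresholds

**Theorem 5.1.** *Assume $(\mathrm R_{n-1})$, and let $I\subset[0,1]$ be a DCC set. There is $\delta_1>0$, depending only on $n$ and $I$, with the following property. Let $(X,\Delta)$ be a pair of dimension $n$, with coefficients in $I$, that has a projective log resolution. Suppose that $(X,\Delta^-)$ is an lc pair with $(1-\delta_1)\Delta\le\Delta^-\le\Delta$. Then $(X,\Delta)$ is lc.*

*Proof.* We may assume that $n\ge2$ and $1\in I$. Choose $\delta\in(0,1)$ such that:

- Theorem 4.1 holds with this $\delta$, in dimension $n-1$, for the DCC set $1-J(I)$;
- every finite sum $\beta>1$ of elements of $I$ satisfies $(1-\delta)\beta\ge1$.

The second condition can be met because these sums form a DCC set. We take $\delta_1=\delta/4$.

Suppose that $(X,\Delta)$ is not lc. We may assume that $X$ is affine, and that $K_X+\Delta$ and $K_X+\Delta^-$ are $\mathbb R$-linearly trivial. Let $\varphi\colon Y\to X$ be a projective log resolution. Let $\Gamma$ be the sum of the strict transform of $\Delta$ and the reduced exceptional divisor. Then
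$$K_Y+\Gamma\sim_{\mathbb R}G,$$
where $G$ is the exceptional divisor whose coefficients are the log discrepancies of $(X,\Delta)$. One of these coefficients is negative.

**Step 1: Choice of a divisor.** Choose an ample divisor $A\le0$ on $Y$. Increase slightly the exceptional coefficients of $G-\varepsilon A$, for a small rational $\varepsilon>0$. This gives a $\mathbb Q$-divisor $G'\ge G$ that still has a negative coefficient, and such that $G-G'$ is ample.

Let $0\neq f\in\mathcal O(X)$ vanish on the images of all exceptional divisors. Let $\tau$ be minimal with $G'+\tau\operatorname{div}f\ge0$. Then some prime divisor $E$ has coefficient zero in $G'+\tau\operatorname{div}f$ and negative coefficient in $G'$. So it also has negative coefficient in $G$.

Write $\Gamma=E+\sum b_jD_j$ with $b_j>0$. Choose positive rational numbers $b_j'<b_j$ close to $b_j$. Then $K_Y+E+\sum b'_jD_j$ is the sum of an ample $\mathbb Q$-divisor and an effective $\mathbb Q$-divisor that does not contain $E$.

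**Step 2: Adjunction.** Let $F=k(E)$ and $\Sigma=\sum D_j|_E$. Consider the multi-graded section ring of $K_Y+E$, the $D_j$ and $A$. Let $\mathcal A$ be its image under restriction to $E$. Let $\kappa$ be the degree of $K_Y+E$, and let $x_j\in\mathcal A$ be the canonical section of $D_j$.

The Cartier operator commutes with residues, so $\mathcal A$ is $(0,1)$-stable. Since $\mathcal A$ contains the image of $\mathcal O(X)$, any valuation that is non-negative on $\mathcal A$ has a center on $E$.

Let $g$ be the function of Definition 3.4 for the weights $b_j$. Apply Lemma 2.3 to $g$. Let $(E',\Sigma')\to(E,\Sigma)$ be a sequence of blow-ups of strata that extracts $\mathcal P$, and put
$$\Theta=\sum_{P\subset\Sigma'}(1-g(P))\,P .$$

By Step 1, for divisible $m$ the elements of $\mathcal A$ of the form $\eta\prod x_j^{mb'_j}$ define a birational map on $E$. These $\eta$ are sections of $\omega_E(\Sigma)^{\otimes m}$. By Proposition 3.5(1) they are sections of $\lfloor m(K_{E'}+\Theta)\rfloor$. So $K_{E'}+\Theta$ is big.

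By Theorem 4.1, the divisor $K_{E'}+(1-\delta)\Theta$ is big. Choose a nonzero section $\eta$ of $\lfloor m(K_{E'}+(1-\delta)\Theta)\rfloor$, with $m$ so large that
$$\lceil m(1-\delta)b_j\rceil\le m(1-\delta/2)\,b_j\quad\text{for all }j.$$
For every divisor $P$ centered on $E$ we have
$$a_P(\eta)\ge m\big((1-\delta)g(P)+\delta\big).\tag{5.1}$$
For toroidal $P$ this follows from Lemma 2.3. For the other $P$ we have $a_P(\eta)\ge m$.

**Step 3: Lifting.** We claim that $y=\eta\prod x_j^{\lceil m(1-\delta)b_j\rceil}$ is almost in $\mathcal A$. If not, let $w$ be given by Proposition 3.2, rescaled as in Lemma 3.3.

Let $g^-$ be the function of Definition 3.4 for the weights $(1-\delta)b_j$. The identity
$$\frac{1-(1-\delta)\beta}{\rho}=(1-\delta)\,\frac{1-\beta}{\rho}+\frac\delta\rho$$
shows that $g^-\le(1-\delta)g+\delta$. If $w|_F$ is non-trivial, then (5.1) and Proposition 3.5(2) give $w(y)\ge0$.

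If $w|_F$ is trivial, then $w(\eta)=-mA(w)$. As $w(y)<0$ we have $A(w)>0$. By Lemma 3.3, $w$ is $\mathbb Z$-valued and $A(w)=1$. The nonzero elements of $\mathcal A$ found in Step 2 show that $\sum b'_jw(x_j)\ge1$. Hence $\beta(w)=\sum b_jw(x_j)>1$. By the choice of $\delta$ we get $(1-\delta)\beta(w)\ge1$, and again $w(y)\ge0$.

Both cases contradict $w(y)<0$, which proves the claim.

**Step 4: The contradiction.** Put $\Delta^\circ=2\Delta^--\Delta$, so that $(1-\delta/2)\Delta\le\Delta^\circ\le\Delta^-$. Define $\Gamma^\circ$ and $G^\circ$ for $\Delta^\circ$ as we defined $\Gamma$ and $G$ for $\Delta$. Since $(X,\Delta^-)$ is lc, we have $G^\circ\ge0$. The coefficient of $E$ in $G^\circ$ is positive, because its coefficient in $G$ is negative.

The degree of $y$ is a divisor $\le m(K_Y+\Gamma^\circ)$, and the difference does not contain $E$. Let $c^{l_N}y^N\in\mathcal A$ be as in Definition 3.1, and let $D_c$ be the degree of $c$. Lifting these elements to $Y$, we obtain effective $\mathbb R$-divisors
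$$R_N=G^\circ+\varepsilon_ND_c+\operatorname{div}\psi_N,\qquad\psi_N\in k(X)^\times\otimes\mathbb R,\quad 0\le\varepsilon_N\to0,$$
that do not contain $E$.

Choose $0\ne h\in\mathcal O(X)$ with $\operatorname{div}_Xh\ge\varphi_*D_c$. Since $G^\circ$ is exceptional, we have $\operatorname{div}_X(\psi_Nh^{\varepsilon_N})\ge0$. Pulling back to $Y$ gives $\operatorname{ord}_E\psi_N\ge-\varepsilon_N\operatorname{ord}_Eh$. So $E$ has positive coefficient in $R_N$ for $N\gg0$, which is a contradiction. ∎

**Theorem 5.2.** *Assume $(\mathrm R_{n-1})$. Then the set of thresholds in Theorem 1 satisfies the ACC.*

*Proof.* Suppose that the sequence $c_i=\operatorname{lct}(X_i,B_i;D_i)$ is strictly increasing. It is bounded by $1/\min I'$, so it has a limit $c$.

The coefficients of $\Delta_i=B_i+cD_i$ lie in the DCC set $(I\cup\{0\})+c\,(I'\cup\{0\})$. They are at most $c/c_i$, which tends to $1$. By the DCC they are at most $1$ for $i\gg0$.

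The pair $(X_i,B_i+c_iD_i)$ is lc, and
$$\frac{c_i}{c}\,\Delta_i\le B_i+c_iD_i\le\Delta_i.$$
By Theorem 5.1, the pair $(X_i,\Delta_i)$ is lc for $i\gg0$. Hence $c_i\ge c$, which is a contradiction. ∎
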